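\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\dg}{\partial^\gamma}
\newcommand{\ls}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\cc}{\mathsf c}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ta}{\tilde\alpha}
\newcommand{\ba}{\bar\alpha}

\title[Time Scale of the Incompressible Limit in MHD]
{The Sharp Time Scale of the Incompressible Limit in Ideal Magneto-Hydrodynamics}
\author{Claude}
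\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study three-dimensional compressible ideal Magneto-Hydrodynamics near a uniform magnetic field, at Mach number $1/\la$. The initial perturbation is localized, its acoustic part is arbitrarily large, and its solenoidal part is small independently of $\la$. We prove that the solutions stay smooth and uniformly bounded for times of order $\la^2$. For every nontrivial limiting datum, their solenoidal part converges to the incompressible solution on $[0,T_\la]$ if and only if $T_\la=o(\la^2)$. On the time scale $\la^2$ we prove convergence to a different, nonlocal system, which extends the Cohen--Kulsrud equation to three dimensions.
\end{abstract}


\maketitle

\section{Introduction}

A barotropic fluid with neither viscosity nor electrical resistivity obeys the equations of compressible ideal Magneto-Hydrodynamics (MHD). In non dimensional form they read
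\begin{subequations}\label{mhd}
\begin{align}
&\dt\rho^\la+\nabla\cdot(\rho^\la v^\la)=0,\\
&\rho^\la(\dt+v^\la\cdot\nabla)v^\la+\la^2\nabla p^\la+H^\la\times(\nabla\times H^\la)=0,\\
&\dt H^\la=\nabla\times(v^\la\times H^\la),\qquad \nabla\cdot H^\la=0 .
\end{align}
\end{subequations}
The unknowns are the pressure $p^\la$, the velocity $v^\la$ and the magnetic field $H^\la$, which depend on $t\ge0$ and $x\in\R^3$. The density is $\rho^\la=\rho(p^\la)$, where $\rho$ is smooth near $0$. We normalize $\rho(0)=\rho'(0)=1$, and we let $(p^\la,v^\la,H^\la)$ tend at infinity to $(0,0,e)$, with $e=(0,0,1)$. Thus the Alfv\'en speed is $1$ and the sound speed is $\la$. The formal limit of \eqref{mhd} for $\la\to\infty$ is the incompressible system
\begin{equation}\label{inc}
\begin{aligned}
&(\dt+w\cdot\nabla)w+\nabla\pi+B\times(\nabla\times B)=0,\\
&\dt B=\nabla\times(w\times B),\qquad \nabla\cdot w=\nabla\cdot B=0 .
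\end{aligned}
\end{equation}

The rigorous theory of such limits starts with Klainerman and Majda \cite{KM,Majda}; for the Euler equations with ill-prepared data see \cite{Ukai,MS}. Ideal MHD with ill-prepared data in the whole space is treated by Jiang, Ju and Li \cite{JJL}, and the joint limit of small Mach and Alfv\'en numbers by Cheng, Ju and Schochet \cite{CJS}. In the presence of a perfectly conducting wall the limit is studied by Wang and Zhang \cite{WZ}, by Secchi \cite{Secchi}, whose paper is our starting point, and by Ju, Wang and Zhang \cite{JWZ}. All these results concern a time interval independent of $\la$.

On the other hand, Bardos, Sulem and Sulem \cite{BSS} proved that small localized perturbations of the uniform field give global solutions of \eqref{inc}; see also \cite{CL,HXY,LY,WeiZ}. These solutions split into two packets of Alfv\'en waves, which travel forever in the directions $\pm e$ and approach a fixed shape. For how long does this picture describe a slightly compressible fluid? The usual energy estimate lets the error grow exponentially, and so it reaches at best times of order $\log\la$. For irrotational gas dynamics and for elastodynamics much longer times are reached by using the decay of all the waves \cite{Sideris,ST}. Alfv\'en waves do not decay, and we know of no earlier result for \eqref{mhd} on a time interval as long as a positive power of $\la$.

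In this paper we answer the question, for ill-prepared data. The solutions exist and are uniformly bounded up to times of order $\la^2$ (Theorem \ref{th-uniform}). They follow the solution of \eqref{inc} as long as $t=o(\la^2)$ (Theorem \ref{th-short}). In the slow time $\tau=t/\la^2$, the magnetic field $\cB$ of the packet which moves with velocity $\mp e$ obeys, in the moving frame, the system
\begin{equation}\label{ck}
\partial_\tau\cB=\nabla\times(\eta\times\cB),\qquad
\nabla\times(\cB\cdot\nabla\eta)=0,\qquad
\nabla\cdot\eta=\pm\tfrac14\,\cB\cdot\nabla|\cB|^2 ,
\end{equation}
where the auxiliary velocity $\eta$ vanishes far ahead of the packet (Theorem \ref{th-long}). No nonzero small packet is at rest for \eqref{ck}. Hence the incompressible approximation breaks down at the time scale $\la^2$ for \emph{every} nontrivial datum (Theorem \ref{th-sharp}). For plane waves $\cB=e+b(\tau,x_3)$ with $b_3=0$ one can take $\eta=\pm\frac14|b|^2e$. Then \eqref{ck} becomes the equation $\partial_\tau b\pm\frac14\partial_3(|b|^2b)=0$ of Cohen and Kulsrud \cite{CK} for the steepening of Alfv\'en waves. We have not found the three-dimensional system in the literature.

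Most of the work goes into the uniform estimate, which occupies Sections \ref{sec-slow} and \ref{sec-uniform}. The two families of slow waves must be separated from each other and from sound up to errors $O(\la^{-2})$, with no loss of derivatives. We do so by means of an explicit matrix which commutes with the symbol of the system. It comes from the conservation of cross helicity, like the second symmetrization of Trakhinin \cite{Trakhinin}. As in \cite{BSS,WeiZ}, we then compare the local energy of each family with a travelling profile; here the profile must include a wake emitted by the other family. Sound is controlled by a normal form in the manner of \cite{Shatah} and by Strichartz estimates, and at the highest order by an identity of Morawetz type \cite{Morawetz} for the full quasilinear system. Theorems \ref{th-short}, \ref{th-long} and \ref{th-sharp} are proved in Sections \ref{sec-short}, \ref{sec-long} and \ref{sec-sharp}. The Appendix collects standard tools.

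\section{Formulation of the problem, notations and main results}

We often omit the index $\la$. Set
\[
\ep=1/\la,\quad H=e+h,\quad n=\tfrac12(|H|^2-1),\quad q=\la p+\ep n,\quad \kappa=\rho'(p)/\rho(p).
\]
Thus $q$ is the scaled total pressure and $p=\ep q-\ep^2n$. In terms of $u=(q,v,h)$, system \eqref{mhd} is $\dt u+Gu=0$, $\nabla\cdot h=0$. Here the operator $G=\sum_jG_j(u)\partial_j$ acts on $U=(Q,V,W)\in\R\times\R^3\times\R^3$ by
\begin{equation}\label{G}
GU=v\cdot\nabla U+
\begin{pmatrix}
(\la/\kappa+\ep|H|^2)\nabla\cdot V-\ep H\cdot(H\cdot\nabla)V\\
\rho^{-1}(\la\nabla Q-H\cdot\nabla W)\\
H\,\nabla\cdot V-H\cdot\nabla V
\end{pmatrix}.
\end{equation}
We write $G(u,\xi)=\sum_jG_j(u)\xi_j$, and $G^0$ for the operator with coefficients $G_j(0)$. The system is symmetric hyperbolic: $A_0G_j=A_j+\la C_j$, with the symmetric matrices defined by
\begin{equation}\label{A}
\begin{gathered}
A_0U\cdot U=\kappa(Q-\ep H\cdot W)^2+\rho|V|^2+|W|^2,\\
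A_jU\cdot U=v_jA_0U\cdot U-2H_jV\cdot W,\qquad C_jU\cdot U=2QV_j .
\end{gathered}
\end{equation}
Hence $H^s$ data, $s\ge3$, give a unique local solution. It can be continued as long as $u$ is bounded in $W^{1,\infty}$ and $p$ stays close to $0$, see \cite[Chapter 2]{Majda}.

The norms of $H^l(\R^3)$, $L^2(\R^3)$ and $L^p(\R^3)$ are denoted by $\|\cdot\|_l$, $\|\cdot\|$ and $|\cdot|_p$. The projections onto solenoidal fields and onto gradients, and also their symbols, are denoted by $P_S$ and $P_G$. With $\jp x=(1+|x|^2)^{1/2}$ we put
\[
\omega(x)=\jp x^{-3},\qquad K(x)=\jp x^{-4},\qquad \Omega_\pm(y)=\int_0^\infty\omega(y\mp se)\,ds .
\]
We use the local norms
\[
\|f\|_{l,y}=\|f\|_{H^l(\{|x-y|<1\})},\qquad [f]_l(y)=\int K(y-y')\|f\|_{l,y'}\,dy' ;
\]
their properties, listed in Lemma \ref{A1}, are used without mention. The letter $R_d$ stands for any Fourier multiplier whose symbol is homogeneous of degree $d$ and is bounded in $C^\infty(\{|\xi|=1\})$ uniformly in $\ep$, and $R=R_0$. The letter $\cc$ stands for any smooth function of $(\ep,\ep q,h,\xi/|\xi|)$. Both may be matrix valued.

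\begin{theorem}[Uniform boundedness]\label{th-uniform}
Let $m\ge20$ be an integer and $\tau_*>0$. There exist $\delta_0,C>0$ with the following property. For all $0<\delta\le\delta_0$ and $M\ge1$ there is $\la_0$ such that, if $\la\ge\la_0$ and the data $u_0^\la=(q_0^\la,v_0^\la,h_0^\la)$ satisfy $\nabla\cdot h_0^\la=0$ and
\begin{equation}\label{data}
\sum_{|\gamma|\le m+6}|\jp x^3\dg u_0^\la|_1\le M,\qquad
\sum_{|\gamma|\le m}|\dg(P_Sv_0^\la,h_0^\la)(x)|\le\delta\,\omega(x),
\end{equation}
then \eqref{mhd} has a unique solution $u^\la\in C([0,\tau_*\la^2];H^{m+1})$. For $0\le t\le\tau_*\la^2$ it satisfies
\begin{equation}\label{uniform}
\begin{gathered}
\|(P_Sv^\la,h^\la)(t)\|_m\le C\delta,\qquad \|(q^\la,P_Gv^\la)(t)\|_m\le CM,\\
|(q^\la,P_Gv^\la)(t)|_\infty\le CM(1+\la t)^{-1}+C\la^{-3/4}.
\end{gathered}
\end{equation}
\end{theorem}

In the next three theorems we keep these hypotheses, with $\delta_0$ possibly smaller, and we assume in addition that
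\begin{equation}\label{conv-data}
(P_Sv_0^\la,h_0^\la)\to(w_0,b_0)\quad\text{in }L^2\text{ as }\la\to\infty .
\end{equation}

\begin{theorem}[Convergence for $t=o(\la^2)$]\label{th-short}
System \eqref{inc} has a unique global solution with data $(w_0,e+b_0)$ and with $(w,B-e)$ bounded in $H^m$. The fields $z^\pm=w\pm(B-e)$ have limits
$z^\pm_\infty=\lim_{t\to\infty}z^\pm(t,\cdot\mp te)$ in $H^{m-1}$. If $T_\la=o(\la^2)$, then
\begin{equation}\label{conv-short}
\lim_{\la\to\infty}\ \sup_{0\le t\le T_\la}\|(P_Sv^\la-w,H^\la-B)(t)\|_{m-1}=0 .
\end{equation}
\end{theorem}

A distributional solution $(\cB,\eta)$ of \eqref{ck} on $[0,\tau_*]\times\R^3$ is called \emph{admissible} if $b=\cB-e\in C([0,\tau_*];L^2)$, $\nabla\cdot b=0$, and
\[
\sum_{|\gamma|\le2}|\dg b|\le\delta_1\omega,\qquad
|\eta|+|\nabla\eta|\le c(\tau)\,\Omega_\pm\quad\text{for some }c\in L^2(0,\tau_*).
\]
Here $\delta_1$ is a small absolute constant, and the sign is that in \eqref{ck}.

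\begin{theorem}[Convergence on the time scale $\la^2$]\label{th-long}
For each sign, system \eqref{ck} has a unique admissible solution $(e+b^\pm,\eta^\pm)$ with $b^\pm(0)=\pm\frac12z^\pm_\infty$. For any $t_\la\to\infty$,
\begin{equation}\label{conv-long}
\lim_{\la\to\infty}\ \sup_{t_\la\le t\le\tau_*\la^2}
\big\|(P_Sv^\la\pm h^\la)(t)\mp2\,b^\pm(t/\la^2,\cdot\pm te)\big\|_{m-1}=0 .
\end{equation}
\end{theorem}

\begin{theorem}[Sharpness]\label{th-sharp}
If $(w_0,b_0)\ne0$, then for every $0<\tau\le\tau_*$
\[
\liminf_{\la\to\infty}\ \sup_{0\le t\le\tau\la^2}\|(P_Sv^\la-w,H^\la-B)(t)\|>0 .
\]
Thus, for $T_\la\le\tau_*\la^2$, \eqref{conv-short} holds if and only if $T_\la=o(\la^2)$.
\end{theorem}

\begin{remark}
(i) The number $\delta_0$ depends neither on $\la$ nor on $M$. By scaling, the theorems apply to smooth localized perturbations of any size, provided the uniform field is strong enough, independently of the Mach number. This is the regime of \cite{BSS}.

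(ii) Global existence and scattering for \eqref{inc} are known in closely related classes \cite{BSS,HXY,LY}; here they come as a by-product.

(iii) Theorem \ref{th-sharp} concerns the approximation. We do not prove that the solutions of \eqref{mhd} become singular at times of order $\la^2$.
\end{remark}

\begin{remark}
Consider, as in \cite{Secchi}, the half-space $x_1>0$ with the perfectly conducting wall condition $v_1=H_1=0$. Extend $v_1,h_1$ as odd functions of $x_1$ and the other components of $u$ as even functions. If the extended data satisfy \eqref{data}, then by uniqueness the solution keeps this symmetry, and the four theorems hold for the initial-boundary value problem. The extension is smooth, for example, when $u_0^\la$ vanishes near the wall; for this class of data see \cite{Secchi95}. We do not treat general data in the half-space, for which normal derivatives may be lost \cite{OS}.
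\end{remark}

From now on $a\ls b$ means $a\le Cb$, with $C$ depending only on $m$, $\tau_*$ and the equation of state. Constants $C_M$ may also depend on $M$. We take $\la$ large in terms of $M$ and $\delta$, and we set $L=\log\la$ and $k=m-6$.

\section{Proof of an a priori estimate for the slow waves}\label{sec-slow}

We write $7\times7$ matrices in blocks, according to the splitting of $U$ into $Q$ and $(V,W)$. Let
\[
\mathcal C_\xi=\{U:\ \xi\cdot W=0\},\qquad J_\pm U=\tfrac12\big(0,P_S(V\pm W),\pm P_S(V\pm W)\big).
\]

\begin{lemma}\label{lem-proj}
Let $\ep$ and $\ep q$ be small and $h$ bounded.

(i) There are projections $\Pi_\pm(u,\xi)$ which commute with $G(u,\xi)$ and have the form
\begin{equation}\label{Pi}
\Pi_\pm(u,\xi)=J_\pm+\begin{pmatrix}\ep^3\cc&\ep^3\cc\\ \ep\cc&\ep^2\cc+\ep q\,\cc\end{pmatrix}.
\end{equation}

(ii) The matrix $G(0,\xi)$ has simple eigenvalues $\pm\la\phi(\xi)$, with $\phi$ even, and corresponding projections $\Theta_\pm(\xi)$. Both $\phi$ and $\Theta_\pm$ are smooth in $\ep$. At $\ep=0$ we have $\phi=|\xi|$, and $\Theta_\pm$ is the orthogonal projection onto $(1,\pm\xi/|\xi|,0)$. The operators $\Pi^0_\pm=\Pi_\pm(0,D)$ and $\Theta=\Theta_+(D)+\Theta_-(D)$ satisfy $G^0\Pi^0_\pm=R_1$, and $(\Pi^0_++\Pi^0_-+\Theta)U=U$ if $\nabla\cdot W=0$.
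\end{lemma}

\begin{proof}
Let $|\xi|=1$, $G'=G(u,\xi)-v\cdot\xi$ and $\mathsf H=\ep H$. The range of $G'$ lies in $\mathcal C_\xi$. Define $N:\mathcal C_\xi\to\mathcal C_\xi$ by
\[
NU=\big(-\mathsf H\cdot P_GV,\ \ \rho^{-1}\{W-\kappa\mathsf H(Q-\mathsf H\cdot W)\},\ \ P_SV\big).
\]
If $U\in\mathcal C_\xi$ and $U'=G'U$, then \eqref{G} gives
\[
Q'-\mathsf H\cdot W'=\la\kappa^{-1}\xi\cdot V,\qquad P_GV'=\la\rho^{-1}Q\xi,\qquad P_SV'=-\rho^{-1}(H\cdot\xi)W .
\]
Therefore
\begin{equation}\label{NG}
NG'=-\rho^{-1}(H\cdot\xi)\,I\quad\text{on }\mathcal C_\xi .
\end{equation}
So $N$ commutes with $G'$ when $H\cdot\xi\ne0$, and by continuity it always does. Since $A_0G'$ is symmetric, $G'$ also commutes with the $A_0$-orthogonal projection onto $\mathcal C_\xi$.

The matrices $N$ and $A_0$ depend only on $(p,\mathsf H,\xi)$. At $p=0$, $\mathsf H=0$ we have $A_0=I$ and $NU=(0,W,P_SV)$, which has the double eigenvalues $0,1,-1$. Let $\Pi_\pm$ be the $A_0$-orthogonal projection onto $\mathcal C_\xi$, followed by the spectral projection of $N$ for the eigenvalues near $\pm1$. It commutes with $G(u,\xi)$, is smooth in $(p,\mathsf H,\xi)$, and equals $J_\pm$ at $p=0$, $\mathsf H=0$.

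Conjugation by $Q\mapsto-Q$ has the effect of changing $\mathsf H$ into $-\mathsf H$. Hence the diagonal blocks of $\Pi_\pm$ are even in $\mathsf H$ and the other two are odd. Next, $N$ has a bounded inverse on the range of $\Pi_\pm$. For a unit vector $U$ in this range write $U=NU'$, $U'=NU''$, $U''=NU'''$. Then $Q''=O(|\mathsf H|)$, hence $P_GV'=O(|\mathsf H|^2)$, hence $Q=O(|\mathsf H|^3)$. Now \eqref{Pi} follows from Taylor's formula and $p=\ep q-\ep^2n$.

For (ii), note that $\ep G(0,\xi)$ is a smooth perturbation of $\sum_jC_j\xi_j$. Its eigenvalues near $\pm1$ are the large roots $\pm\phi$ of $\phi^4-(1+\ep^2)\phi^2+\ep^2\xi_3^2=0$. Their eigenvectors lie in $\mathcal C_\xi$. By \eqref{NG} they are eigenvectors of $N$ with small eigenvalues, so they span the third spectral subspace of $N$. On the other two, $G(0,\xi)=-\xi_3N^{-1}$ is smooth up to $\ep=0$. This proves (ii).
\end{proof}

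Define $\mathcal Z_\pm U=P_S(V'\pm W')$, where $U'=\Pi^0_\pm U$. Let $Z=\mathcal Z_\pm U$. We solve the identity $U'=J_\pm U'+(\Pi^0_\pm-J_\pm)U'$ for $U'$ and use \eqref{Pi}. This gives the second of the following formulas; the first is immediate, and the third follows from the second and \eqref{G}:
\begin{equation}\label{Z}
\begin{gathered}
Z=P_S(V\pm W)+\ep RQ+\ep^2R(V,W),\\
\Pi^0_\pm U=\tfrac12(0,Z,\pm Z)+(\ep^3RZ,\ep^2RZ,\ep^2RZ),\qquad
\mathcal Z_\pm G^0=(\mp\partial_3+\ep^2R_1)\mathcal Z_\pm .
\end{gathered}
\end{equation}

Let now $u\in C([0,T];H^{m+1})$, $T\le\tau_*\la^2$, be a solution with data as in \eqref{data}. At low order we use the conservative variables $\hat u=(\hat q,\rho v,h)$, where $\hat q=\la(\rho-1)+\ep h_3$. We have
\begin{equation}\label{hat}
\hat u-u=\big(\ep\,\cc\,(q-\ep n)^2-\tfrac\ep2|h|^2,\ \ \cc\,(\ep q-\ep^2n)v,\ \ 0\big).
\end{equation}
We split $u=u^s+\bar u+r$ into a slow part, a free sound wave and a remainder, by setting
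\[
Z^\pm=\mathcal Z_\pm\hat u,\qquad u^s=\tfrac12(0,Z^++Z^-,Z^+-Z^-),\qquad \bar u=\exp(-tG^0)\Theta u_0 .
\]
We also write $\tilde u=u-\bar u$, $u^{(j)}=(\ep\dt)^ju$ and $\tilde u^{(j)}=(\ep\dt)^j\tilde u$. At the highest order the slow waves are measured by
\[
U^\pm_\gamma=\Pi^0_\pm\dg u+\Op(\tilde\Pi_\pm)\dg u,\qquad |\gamma|=m,\qquad \tilde\Pi_\pm=\Pi_\pm(u,\xi)-\Pi_\pm(0,\xi),
\]
where $\Op$ is the localized quantization of Lemma \ref{A2}. For $l\in\{k,m\}$ we define the \emph{amplitudes}
\begin{gather*}
\sigma_\pm=[Z^\pm]_{m-1}+\sum_{|\gamma|=m}[U^\pm_\gamma]_0,\qquad
\ba=[\bar u]_{m+1},\qquad
\ta_l=[r]_l+\sum_{j=2}^4[\tilde u^{(j)}]_{l-j},\\
\sigma=\sigma_++\sigma_-,\qquad \alpha_l=\ba+\ta_l,\qquad \beta_l=\alpha_l+\ep^2\sigma,\qquad \mu_l=\alpha_l+\sigma .
\end{gather*}
They are functions of $(t,x)$, each comparable to its convolution with $K$. The index $l$ is omitted when $l=m$. The harmless interactions are collected in
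\[
\fs=\sigma_+\sigma_-+\beta\mu .
\]
In the rest of this section we assume that on $[0,T]$
\begin{equation}\label{set}
\|\tilde u\|_m\le1,\qquad |\sigma|_\infty+|\ta|_\infty\le1 .
\end{equation}
By Lemma \ref{lem-proj}(ii), $\|\bar u\|_{m+1}\ls M$ and $\|(P_S\bar v,\bar h)\|_m\ls\ep M$. Hence
\[
\ep\mu\le1,\qquad \mu_l\le1+\alpha_l,\qquad \|(\ep q,h)\|_m\le2,\qquad |\ep q|_\infty\le C_M\ep .
\]
In particular the coefficients $\cc$ are bounded in the norms $\|\cdot\|_{m,y}$ independently of $M$.

\begin{lemma}\label{lem-rec}
For $l\in\{k,m\}$,
\begin{equation}\label{rec}
\begin{gathered}
{[u]_l}\ls\mu_l,\qquad [q]_l+[\nabla\cdot v]_{l-1}\ls\alpha_l,\\
[v\pm h]_l+[Z^\pm]_l\ls\sigma_\pm+\beta_l,\qquad [u^{(1)}]_{l-1}\ls\alpha_l+\ep\sigma .
\end{gathered}
\end{equation}
Let $\mathfrak r=K*(\ep\alpha\mu+\ep^2\mu^2)$ and $U^\pm_\gamma=(Q^\pm,V^\pm,W^\pm)$. Then
\begin{equation}\label{rows}
[Z^\pm]_m\ls\sigma_\pm+\mathfrak r,\quad
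[V^\pm\mp W^\pm]_0\ls\ep^2\sigma_\pm+\mathfrak r,\quad
[Q^\pm]_0\ls\ep^3(\sigma_\pm+K*\mu^2).
\end{equation}
\end{lemma}

\begin{proof}
The fields $Z^\pm$ are solenoidal. So $u=u^s+\bar u+r$ gives the second bound in \eqref{rec}, and for $l=k$ also the first and the third. For $|\gamma|=m$ we have
\begin{equation}\label{UZ}
U^\pm_\gamma-\dg\Pi^0_\pm\hat u=\Op(\tilde\Pi_\pm)\dg u+\dg\Pi^0_\pm(u-\hat u).
\end{equation}
By \eqref{Pi} and \eqref{hat}, the norm $[\,\cdot\,]_0$ of the right side is $\ls K*(\ep\alpha[u]_m+\ep^2[u]_m^2)$, and that of its first component is $\ls\ep^3K*[u]_m^2$. We express $\Pi^0_\pm\hat u$ by \eqref{Z} and absorb the term $\ep^2[Z^\pm]_m$. Since $\ep[u]_m\le1$, we get
\[
[Z^\pm]_m\ls\sigma_\pm+K*(\ep\alpha[u]_m+\ep^2[u]_m^2)\ls\sigma_\pm+\alpha+\ep[u]_m .
\]
Therefore $[u]_m\ls\mu$. Now \eqref{rows} follows from \eqref{Z} and \eqref{UZ}, and the third bound in \eqref{rec} follows from $\mathfrak r\ls\beta$. The last one is read from $u^{(1)}=-\ep Gu$.
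\end{proof}

\begin{lemma}\label{lem-low}
We have
\begin{equation}\label{elsasser}
(\dt\mp\partial_3)Z^\pm+P_S\nabla\cdot(Z^\mp\otimes Z^\pm)=F^\pm,
\end{equation}
where $\nabla\cdot(a\otimes b)=\sum_j\partial_j(a_jb)$ and, for $l\in\{k,m\}$,
\[
[F^\pm]_{l-1}\ls\ep^2\sigma_\pm+K*(\beta_l\mu_l).
\]
In particular $[(\dt\mp\partial_3)Z^\pm]_{m-1}\ls\ep^2\sigma_\pm+K*\fs$.
\end{lemma}

\begin{proof}
With $F_1=\rho v\otimes v-h\otimes h$ and $F_2=v\times h+(1-\rho)v\times e$, system \eqref{mhd} reads
\[
\dt\hat u+G^0\hat u=\big(\ep(\nabla\times F_2)_3,\ \ \la\nabla(\hat q-q)-\nabla\cdot F_1,\ \ \nabla\times F_2\big).
\]
We apply $\mathcal Z_\pm$ and use \eqref{Z}. The right side is in divergence form, so only multipliers $R_1$ occur. The local $H^l$ norms of $F_1$, $F_2$ and $\la(\hat q-q)$ are $\ls\mu_l^2$. Hence the terms $\ep RQ+\ep^2R(V,W)$ in \eqref{Z} contribute at most $C\ep^2K*\mu_l^2$. The projection $P_S$ removes the gradient. In $P_S(-\nabla\cdot F_1\pm\nabla\times F_2)$ we replace $\rho$ by $1$ and $u$ by $u^s$, with an error $\ls K*(\beta_l\mu_l)$. What remains is $-P_S\nabla\cdot(Z^\mp\otimes Z^\pm)$. The term $\ep^2R_1Z^\pm$ is bounded by \eqref{rows} if $l=m$, and by the definition of $\sigma_\pm$ if $l=k$.
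\end{proof}

The next lemma is the point where a loss of derivatives is avoided.

\begin{lemma}\label{lem-top}
The components of $S=(\dt+G)U^\pm_\gamma$ satisfy
\begin{equation}\label{adm}
[S_Q]_0\ls K*(\fs+\ep\mu^2),\qquad [S_V]_0+[S_W]_0\ls K*\fs .
\end{equation}
\end{lemma}

\begin{proof}
We drop the sign from $J,\Pi^0,\tilde\Pi$, and we call a term \emph{good} if it satisfies \eqref{adm}. Write $\tilde G=G-G^0=\mathcal T+\mathcal D+\mathcal E$, where
\[
\mathcal TU=v\cdot\nabla U-(0,h\cdot\nabla W,h\cdot\nabla V),\qquad \mathcal DU=(0,0,h\,\nabla\cdot V).
\]
By \eqref{G} the coefficients of $\mathcal E$ have the form
\begin{equation}\label{E}
\mathcal E_j=\begin{pmatrix}0&\cc q+\ep\cc h\\ \cc q+\ep\cc h&\ep\cc q+\ep^2\cc h\end{pmatrix}.
\end{equation}
Moreover
\begin{equation}\label{null}
\mathcal T_jJ=J\mathcal T_j=(v\mp h)_jJ,\qquad \mathcal DJ=0 .
\end{equation}
Since $\Pi^0$ commutes with $G^0$,
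\begin{equation}\label{S}
\begin{aligned}
S={}&\tilde G\Pi^0\dg u-\Pi^0\dg(\tilde Gu)+G\Op(\tilde\Pi)\dg u\\
&-\Op(\tilde\Pi)\dg(Gu)+\Op(\dt\tilde\Pi)\dg u .
\end{aligned}
\end{equation}

Let us say that a symbol has size $\theta(y)$ if, for $|\xi|=1$, the norm $\|\cdot\|_{m,y}$ of each of its $\xi$-derivatives is $\ls\theta(y)$. Block by block, the sizes of $\Pi^0-J$, $\tilde\Pi$, $\tilde G_j$ and $G_j-\la C_j$ are
\[
\begin{pmatrix}\ep^3&\ep^3\\ \ep&\ep^2\end{pmatrix},\quad
\begin{pmatrix}\ep^3\mu&\ep^3\mu\\ \ep\mu&\ep\alpha+\ep^2\mu\end{pmatrix},\quad
\begin{pmatrix}\mu&\alpha+\ep\mu\\ \mu&\mu\end{pmatrix},\quad
\begin{pmatrix}\mu&\alpha+\ep\\ \mu&1+\alpha\end{pmatrix}.
\]
The diagonal blocks of $C_j$ vanish. We multiply these sizes and use $\ep\mu\le1$. We find that each of the products
\begin{equation}\label{list}
\tilde G_j(\Pi^0-J),\quad (\Pi^0-J)\tilde G_j,\quad \mathcal E_jJ,\quad J\mathcal E_j,\quad G_j\tilde\Pi,\quad \tilde\Pi(G_j-\la C_j)
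\end{equation}
has size
\[
\mathsf S=\begin{pmatrix}\mu&\alpha+\ep\mu\\ \mu&\beta\end{pmatrix}.
\]
The derivatives of $q$ and of $(v,h)$ up to order $m$ have local norms $\ls\alpha$ and $\ls\mu$, respectively. So a symbol of size $\mathsf S$ applied to them gives a good term. Since $|\ep\dt q|\ls\beta$ and $|\dt h|\ls\mu$, the symbol $\dt\tilde\Pi$ and its $\xi$-derivatives are pointwise $\ls\mathsf S$. Thus the last term of \eqref{S} is good.

In the other four terms we first discard $\mathcal DJ=0$. Then we replace the multipliers $J$ and $\Pi^0-J$ by $\Op(J)$ and $\Op(\Pi^0-J)$, we put $m+1$ derivatives on $u$ by the Leibniz rule, and we move the coefficients to the left of $\Op$. By Lemma \ref{A2} each error is bounded, up to convolution with $K$, by the product of the sizes of the two factors applied to $(\alpha,\mu)$. So the errors are good for the products \eqref{list}. Three cases remain.
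\begin{itemize}
\item For $\la\tilde\Pi C_j$ no error arises, because $C_j$ is constant.
\item For $\mathcal TJ$ and $J\mathcal T$ the coefficient is $v\mp h$ and only $v\pm h$ is differentiated, by \eqref{null}. The errors are $\ls K*([v+h]_m[v-h]_m)\ls K*\fs$.
\item For $J\mathcal D$ we treat $\nabla\cdot v$ as a single function. The errors are $\ls K*([h]_m[\nabla\cdot v]_{m-1})\ls K*\fs$.
\end{itemize}
Therefore, modulo good terms,
\[
S=\sum_j\Op(b_j)\partial_j\dg u,\qquad b_j=[\tilde G_j,\Pi^0]+[G_j,\tilde\Pi]-\mathcal D_jJ ,
\]
where the brackets are commutators of matrices. Lemma \ref{lem-proj} and \eqref{null} give $\sum_jb_j\xi_j=0$. Since $C_jU=(V_j,Qe_j,0)$, the above list and \eqref{null} show that
\[
b_jU=b_j'U+\mathsf bV_j,\qquad \mathsf b=-\la\tilde\Pi(1,0,0)-J(0,0,h),
\]
with $b_j'$ of size $\mathsf S$. Taking $U=(0,\xi,0)$ we get $\mathsf b=-\sum_j\xi_jb_j'(0,\xi,0)$ for $|\xi|=1$. Hence $b_j$ itself has size $\mathsf S$, and Lemma \ref{A2}(iii) completes the proof.
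\end{proof}

\begin{lemma}\label{lem-line}
For $0\le t\le T$ and $y\in\R^3$,
\begin{equation}\label{line}
\sigma_\pm(t,y\mp te)\ls\sigma_\pm(0,y)+K*\Big\{\int_0^t\fs\,ds+\ep^2\Big(\int_0^t(\sigma_\pm+\mu^2)^2ds\Big)^{1/2}\Big\}(y),
\end{equation}
where the integrands are evaluated at $(s,\cdot\mp se)$.
\end{lemma}

\begin{proof}
Write $U=U^\pm_\gamma=(Q,V,W)$, $\chi=\exp(-\jp{x\pm te-y})$ and $I(t)=\int\chi^2A_0U\cdot U\,dx$. Set $\operatorname{Div}A=\dt A_0+\sum_j\partial_jA_j$. Then
\[
I'=\int\nabla\chi^2\cdot\mathcal J+\chi^2(\operatorname{Div}A\,U+2A_0S)\cdot U\,dx ,
\]
where, by \eqref{A}, the flux in the moving frame is
\[
\mathcal J=2\la QV+(v\mp h)\,A_0U\cdot U\pm H\big\{\kappa(Q-\ep H\cdot W)^2+(\rho-1)|V|^2+|V\mp W|^2\big\}.
\]
With $D_t=\dt+v\cdot\nabla$ we have $\operatorname{Div}A=D_tA_0+(\nabla\cdot v)A_0$, $|D_tp|\ls\alpha$ and $|D_tH|\ls\mu$. Hence
\[
|\mathcal J|+|\operatorname{Div}A\,U\cdot U|\ls\big\{\la|Q|+|V\mp W|+(\ep^2+\sigma_\mp+\beta)|U|\big\}|U| .
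\]
Also $|A_0S\cdot U|\ls(|S_V|+|S_W|+\ep|S_Q|)|U|+|S_Q||Q|$. From \eqref{rows} and \eqref{adm} we obtain
\[
I'\ls(\ep^2\sigma_\pm+K*\fs)\sqrt I+\ep^4(\sigma_\pm+K*\mu^2)^2 ,
\]
with the right side evaluated at $(t,y\mp te)$. The last term accounts for the product of $Q$ with the part $\ep K*\mu^2$ of the bound on $S_Q$. We integrate this inequality in time and convolve with $K$ in $y$. Note that $\|U\|_{0,y\mp te}\ls\sqrt I\ls[U]_0(y\mp te)$. For $Z^\pm$ we integrate the last bound of Lemma \ref{lem-low} along the line. Adding the results and using Minkowski's inequality, we get \eqref{line} with the additional term $\ep^2\int_0^t\sigma_\pm(s,y\mp se)ds$. Gronwall's lemma removes it, because $\ep^2T\le\tau_*$.
\end{proof}

\section{Proof of Theorem \ref{th-uniform}}\label{sec-uniform}

By \eqref{data} and Lemma \ref{A3}, $\ba\ls M\,K*\mathcal K$, where $\mathcal K$ is defined in \eqref{kernel}. It follows that
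\begin{equation}\label{free}
\begin{gathered}
|\ba(t)|_\infty\ls M\jp{\la t}^{-1},\qquad
\int_0^\infty\ba^2(t,y\mp te)\,dt\le C_M\ep\jp y^{-2},\\
\ba(t,x)\le C_M(\la t)^{-2}\quad\text{if }t\ge1,\ |x|\le5t .
\end{gathered}
\end{equation}
For the second bound, note that $\la t-\phi^*(y\mp te)$ has time derivative at least $\la/2$, and use Minkowski's inequality. For the third, split the convolution at $|x'|=\la t/2$.

We set up a continuity argument. Let
\[
\|g\|_{\mathcal F}=\la^2(|g|_8+|g|_\infty)+\la^{3/4}\|g\| .
\]
We say that the slow waves are \emph{controlled by $D$} on $[0,T]$ if there are nonnegative functions $a_\pm(s,x)$ and $g_\pm(y)$ such that
\begin{equation}\label{H1}
\begin{gathered}
\sigma_\pm(t,y\mp te)\le D\omega(y)+\cW_\pm(t,y)+g_\pm(y),\qquad
\cW_\pm(t,y)=\int_0^ta_\pm(s,y\mp2se)\,ds,\\
\|a_\pm(\cdot,x)\|_{L^2(0,T)}\le D\ep\,\omega(x),\qquad \|g_\pm\|_{\mathcal F}\le D .
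\end{gathered}
\end{equation}
The three terms describe the packet, the wake emitted by the opposite packet, and a background produced by sound. A majorant of this form keeps its form under convolution with $K$, with $D$ replaced by $CD$. At this cost we may and do suppose that $\cW_\pm$ and $g_\pm$ are convolutions with $K$. For the remainder we put
\[
\ell(t)=|\ta_k(t)|_\infty,\qquad \Gamma_\pm(y)=\int_0^T\ta^2(t,y\mp te)\,dt ,
\]
and we consider the bounds
\begin{equation}\label{H2}
\sup_{[0,T]}\|\ta\|\le D'\ep^{3/4},\qquad \|\ell\|_{L^2(0,T)}\le D'\ep,\qquad |\Gamma_\pm|_8+|\Gamma_\pm|_\infty\le(D'\ep)^2 .
\end{equation}
\emph{We assume \eqref{set}, \eqref{H1} and \eqref{H2}, with $D=\delta^{3/4}$ and $D'=\delta^{1/2}$.} We shall show that $D$ and $D'$ can then be replaced by $C\delta$ and $C\delta^{3/4}$. Mixed norms $L^pL^q$ are taken over $(0,T)\times\R^3$. The source terms for sound will be bounded by
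\[
\ft=C_M\ba\mu+\sigma\ta+\ell\ta+\ep^2\sigma^2 .
\]

\begin{lemma}\label{lem-cons}
We have $\|\cW_\pm(T)\|+|\cW_\pm(T)|_\infty\ls D\ep$ and
\begin{gather}
\Big(\int_0^t\cW_\mp^2(s,y\mp2se)\,ds\Big)^{1/2}\ls D\ep\int_0^t\omega(y\mp2se)\,ds,\label{wake}\\
\|\sigma_+\sigma_-(t)\|\ls D^2\jp t^{-3}+\nu(t),\qquad \|\nu\|_{L^2(0,T)}\le\ep,\label{product}\\
\|\alpha\mu+\ft\|_{L^2L^2}\le C_M\ep^{1/2},\qquad \int_0^T\!\!\int\ft\,\ta\,dx\,dt\ls\delta^{3/2}\ep^{3/2}.\label{tbounds}
\end{gather}
Moreover $\ft\le\ft_1+\ft_2$, with $\|\ft_1\|_{L^1L^2}\ls\delta\ep^{3/4}$ and $\|\ft_2\|_{L^2L^1}\ls L\ep$.
\end{lemma}

\begin{proof}
Write $y_\perp=(y_1,y_2)$. Since $\int\omega\,dy_3\ls\jp{y_\perp}^{-2}$, the Cauchy--Schwarz inequality with the weight $\omega$ gives
\[
\|\cW_\pm(T)\|^2\ls\int\!\!\int_0^T\jp{x_\perp}^{-2}\frac{a_\pm^2(s,x)}{\omega(x)}\,ds\,dx\ls D^2\ep^2\int\jp{x_\perp}^{-2}\omega\,dx\ls D^2\ep^2 .
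\]
The $L^\infty$ bound follows, as $\cW_\pm$ is a convolution with $K$. Next,
$\cW_\mp(s,y\mp2se)=\int_0^sa_\mp(s-s',y\mp2s'e)\,ds'$, and Minkowski's inequality gives \eqref{wake}.

To obtain \eqref{product} we multiply the two bounds \eqref{H1}. The product of the packets has $L^2$ norm $\ls D^2\jp t^{-3}$. The product of a packet and a wake is $O(\ep)$ in $L^2L^2$, by \eqref{wake}. All other products are $O(\ep^2)$ in $L^\infty L^2$.

We now cut $\omega$ at $|y|=\la$ and $\cW_\pm(T,y)$ at the height $D\ep^2$. This gives $\sigma_\pm(t,y\mp te)\le\sigma'_\pm(y)+\sigma''_\pm(y)$, with
\[
|\sigma'_\pm|_1\ls L,\qquad \|\sigma'_\pm\|+|\sigma'_\pm|_\infty\ls D,\qquad |\sigma''_\pm|_\infty\ls D\ep^2,\qquad \|\sigma''_\pm\|\ls D\ep^{3/4}.
\]
Let $\ft_2=C(\ta+\ep^2)\sum_\pm\sigma'_\pm(x\pm te)$. The bound on $|\Gamma_\pm|_\infty$ gives $\|\ft_2\|_{L^2L^1}\ls L\ep$ and $\iint\ft_2\ta\ls L\ep^2$. The other terms of $\ft$ have norm in $L^1L^2$ at most
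\[
C_M\ep L+C(DD'+D'^2)\ep^{3/4}\ls\delta\ep^{3/4}.
\]
This proves the last assertion and the second part of \eqref{tbounds}. The first part follows from $\|\ba\mu\|_{L^2L^2}\le C_M\ep^{1/2}$, $\|\sigma\ta\|_{L^2L^2}\ls\ep$ and $\ell+|\ta|_\infty\ls\|\ta\|\le\ep^{3/4}$.
\end{proof}

\begin{lemma}\label{lem-slow}
The slow waves are controlled by $C\delta$.
\end{lemma}

\begin{proof}
We estimate the right side of \eqref{line} for the upper sign; the other case is the same. By \eqref{data}, \eqref{Pi}, \eqref{Z}, \eqref{hat} and Lemma \ref{A3} at $t=0$, we have $\sigma_+(0)\ls(\delta+C_M\ep)\omega$.

On the line $x=y-se$ we have $\sigma_-\ls D\omega_-+\cW_-+g_-$, where $\omega_-=\omega(y-2se)$ and $\cW_-$, $g_-$ are evaluated at $(s,y-2se)$. Hence
\[
\fs\ls\sigma_+(\sigma_-+\alpha+\ep^2\sigma_+)+D\omega_-(\ta+D\ep^2)+D\omega_-\ba+\cW_-^2+g_-^2+\ta^2+\ba^2 .
\]
We integrate over $0\le s\le t$ and treat the terms in turn.
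\begin{itemize}
\item We have $\int(\sigma_-+\alpha+\ep^2\sigma_+)ds\ls D'$, and the majorant in \eqref{H1} increases with $t$. So the first term gives a majorant of the form \eqref{H1} with constant $CDD'$.
\item The second term gives a wake with density $a(s,x)=D\omega(x)\{\ta(s,x+se)+D\ep^2\}$. By the bound on $|\Gamma_-|_\infty$ its constant is $CDD'$.
\item If $s\le\max(1,|y|/4)$, then $\omega_-\ls\omega(y)$, and the third term contributes $C_M\ep L\,\omega(y)$. For the other $s$ the last bound in \eqref{free} applies. It gives a wake with density $C_M\ep^2\jp s^{-2}\omega(x)$, whose constant is $C_M\ep$.
\item By \eqref{wake}, $\int\cW_-^2ds$ is at most a wake with density $CD^2\ep^2\omega(x)$, whose constant is $CD^2$.
\item Since $g_-^2\ls D\ep^2g_-$, we have $\|\int_0^Tg_-^2ds\|_{\mathcal F}\ls D^2$.
\item By \eqref{H2}, $|\Gamma_+|_1\le TD'^2\ep^{3/2}$. Interpolation with the $L^\infty$ bound gives $\|\Gamma_+\|_{\mathcal F}\ls D'^2=\delta$.
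\item The function $\ep\jp y^{-2}$ in \eqref{free} is $\ls\ep^{1/4}\omega(y)$ for $|y|\le\la^{3/4}$. Its restriction to $|y|>\la^{3/4}$ has $\mathcal F$-norm $\ls\ep^{7/32}$.
\end{itemize}
For the last term of \eqref{line} we use
\[
\sigma_++\mu^2\ls\sigma_++D^2\omega_-^2+(\cW_-+g_-+\alpha)^2 .
\]
The first summand contributes $C\ep$ times the majorant in \eqref{H1}. The second contributes at most
\[
CD^2\ep^2\sup_{s\le t}\omega_-\ls D^2\ep^2\Big(\omega(y)+\int_0^t\omega_-\,ds\Big),
\]
which is of the form \eqref{H1} with constant $CD^2$. The third has norm at most $C_M\ep^{1/2}$ in $L^2L^2$. After convolution with $K$ its contribution has $\mathcal F$-norm at most $C_M\ep^{1/2}$. For large $\la$ the sum of all the constants is $\ls\delta$.
\end{proof}

We turn to the remainder. We shall meet products of a coefficient $\cc$ and at least two factors $\dg u^{(j)}$ or $\dg\tilde u^{(j)}$. Each factor has $j\le4$ and order $|\gamma|+j\le m$, and the total order is at most $m+1$. All factors but one have order at most $(m+1)/2\le k-2$, so they can be estimated in $L^\infty$ by the amplitudes with $l=k$. A factor is $\ls\mu_l$ if $j=0$, $\ls\alpha_l+\ep\sigma$ if $j=1$, and $\ls\alpha_l$ if $j\ge2$. In every case it is $\ls1+\ba$. We keep two of the factors and use the last bound for the others. Since $\ta_k\le\min(\ta,\ell)$, we find
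\begin{equation}\label{tame}
\|\text{product}\|_{0,y}\ls
\begin{cases}\ft+\ep\sigma^2&\text{if it contains at least one time derivative,}\\ \ft&\text{if it contains at least two.}\end{cases}
\end{equation}
Let $\cN=-\tilde Gu$ and $f=\Theta\tilde u$. Then
\begin{equation}\label{eq-f}
\dt\tilde u+G^0\tilde u=\cN,\qquad \dt f+G^0f=\Theta\cN,\qquad f(0)=0 .
\end{equation}

\begin{lemma}\label{lem-E}
We have $r=f+E_0$ and $\tilde u^{(j)}=(-\ep G^0)^jf+E_j$ for $j=2,3,4$, where $E(t)=\sum_j\|E_j(t)\|_{m-j}$ satisfies
\[
\|E\|_{L^2(0,T)}\ls D\ep,\qquad \sup_{[0,T]}E\le C_M\ep .
\]
\end{lemma}

\begin{proof}
Let $\Pi^0=\Pi^0_++\Pi^0_-$, so that $\tilde u=f+\Pi^0u$. By \eqref{Z} and \eqref{eq-f},
\begin{align*}
E_0&=\Pi^0(u-\hat u)+\ep^2R(Z^+,Z^-),\\
E_j&=(-\ep G^0)^j\Pi^0u+\ep\sum_{i<j}(-\ep G^0)^{j-1-i}(\ep\dt)^i\cN .
\end{align*}
The operator $\ep G^0$ has bounded coefficients, and $(\ep G^0)^j\Pi^0=\ep^jR_j\Pi^0$. The last two components of $\mathcal Tu$ are bilinear in $v+h$ and $v-h$. Hence \eqref{rec} and \eqref{E} for $i=0$, and \eqref{tame} for $i\ge1$, give
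\[
\|(\ep\dt)^i\cN\|_{m-1-i,y}\ls\sigma_+\sigma_-+\ep\sigma^2+\alpha\mu+\ft .
\]
Using also \eqref{hat} and \eqref{rows} we obtain $E\ls\ep^2\|\sigma\|+\ep\|\sigma_+\sigma_-\|+\ep\|\alpha\mu+\ft\|$. We conclude by Lemma \ref{lem-cons}.
\end{proof}

\begin{lemma}\label{lem-strich}
We have $f=f_0+f_1$, where
\begin{gather*}
\|f_0\|_{L^2H^k}+\|f_0\|_{L^\infty H^k}\ls D\ep,\\
\|f_1\|_{L^\infty H^k}\ls\delta\ep^{3/4},\qquad \|f_1\|_{L^2W^{k,\infty}}\ls L^{1/2}\ep^{5/4}.
\end{gather*}
\end{lemma}

\begin{proof}
We insert $u=u^s+\bar u+r$ in $\cN$. Write $u^s=(0,v^s,h^s)$ and $H^s=e+h^s$. The terms with a factor $\bar u$ or $r$ are $\ls\ft$ in the norm $\|\cdot\|_{m-2,y}$; they include all terms containing $q$ or $\nabla\cdot v$. So are the terms with a coefficient $\ep^2$. By \eqref{G} there remain constant linear combinations of $\nabla\cdot(Z^\mp\otimes Z^\pm)$ and, in the first component, $\ep$ times
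\begin{align*}
h^s\cdot\nabla v^s_3+h^s\cdot(H^s\cdot\nabla)v^s={}&\nabla\cdot\big\{v^s_3h^s+\tfrac18(|Z^+|^2-|Z^-|^2)H^s\big\}\\
&+\tfrac14\big\{Z^+\cdot(H^s\cdot\nabla)Z^--Z^-\cdot(H^s\cdot\nabla)Z^+\big\}.
\end{align*}
Thus
\[
\cN=\sum_j\partial_j\mathcal M_j+\cN',\qquad \|\cN'\|_{m-2,y}\ls\ft+\ep\sigma_+\sigma_- .
\]
Here $\mathcal M_j$ is a bilinear form in $Z^+$ and $Z^-$, plus $\ep$ times a polynomial in $(Z^+,Z^-)$ with terms of degree two and three. On the range of $\Theta$ we have $G^0=i\la\phi(D)(\Theta_+-\Theta_-)$. So we may define
\[
f_0=(G^0)^{-1}\Theta\sum_j\partial_j\mathcal M_j=\ep R\mathcal M .
\]
Then $\|f_0\|_{m-1}\ls\ep\|\sigma_+\sigma_-\|+\ep^2D^2$, and \eqref{product} gives the first assertion. The function $f_1=f-f_0$ lies in the range of $\Theta$ and solves
\[
\dt f_1+G^0f_1=\Theta\cN'-\ep R\,\dt\mathcal M,\qquad \|f_1(0)\|_{m-1}\ls\ep .
\]
Lemma \ref{lem-low} and $\mu\le\la$ give $[\dt Z^\pm]_{m-2}\ls\sigma_\pm+\la\beta$. Hence
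\[
\ep\|\dt\mathcal M\|_{m-2,y}\ls\ep\sigma_+\sigma_-+\beta\sigma\ls\ft+\ep\sigma_+\sigma_- .
\]
We apply Lemma \ref{A3}(ii) with $l=k$, $\Phi_1=C(\ft_1+\ep\sigma_+\sigma_-)$ and $\Phi_2=C\ft_2$. By Lemma \ref{lem-cons} its right side is $\ls\delta\ep^{3/4}$.
\end{proof}

It remains to estimate the derivatives of $f$ of order $m$. Let $\varphi_\pm$ be the first component of $\Theta_\pm f$. By Lemma \ref{lem-proj}(ii), $\Theta_\pm f=R\varphi_\pm$. The first components of $(-\ep G^0)^2f$ and $(-\ep G^0)^3f$ are $-\phi(D)^2(\varphi_++\varphi_-)$ and $i\phi(D)^3(\varphi_+-\varphi_-)$. We solve for $\varphi_\pm$ and use Lemma \ref{lem-E}. This gives
\begin{equation}\label{f2}
\nabla^mf=f_2+E',\qquad f_2=R\mathcal Q,\qquad \mathcal Q=(\nabla^{m-2}\tilde q^{(2)},\nabla^{m-3}\tilde q^{(3)}),\qquad \|E'\|\ls E .
\end{equation}

\begin{lemma}\label{lem-mor}
We have $\|f_2\|_{L^\infty L^2}\ls D\ep^{3/4}$ and, for all $y$ and both signs,
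\[
\int_0^T[f_2]_0^2(t,y\mp te)\,dt\ls L\ep^{5/2}.
\]
\end{lemma}

\begin{proof}
Let $Y=\dg\tilde u^{(j)}$, with $2\le j\le4$ and $|\gamma|\le m-j$. We differentiate the equation $(\dt+G)\tilde u=-\tilde G\bar u$. The derivatives of its right side are at most $C_M\ba\mu$, and the commutator is covered by \eqref{tame}. Thus
\begin{equation}\label{eq-Y}
(\dt+G)Y=F_Y,\qquad \|F_Y\|_{0,y}\ls\ft,\qquad [Y]_0\ls\ta .
\end{equation}
Moreover $|\operatorname{Div}A|\ls\mu_k$ and $\mu_k\ta\ls\ft$. By Lemma \ref{lem-E}, $\|Y(0)\|\le C_M\ep$. So the energy identity and \eqref{tbounds} give $\|Y(t)\|^2\ls\delta^{3/2}\ep^{3/2}$. This proves the first assertion.

Fix $y$ and a sign. Put $X=x\pm te-y$ and
\[
\|F\|_\star^2=\int_0^T\!\!\int\jp X^{-1}|F|^2dx\,dt,\qquad \psi=\sum_{1\le2^i\le2\la^3}(4^i+|X|^2)^{1/2}.
\]
Then $|\nabla^j\psi|\ls L\jp X^{1-j}$ for $j\ge1$, $\Delta^2\psi\le0$ and $\nabla^2\psi\ge0$. For $|X|\le\la^3$ we also have $\nabla^2\psi\ge c\jp X^{-1}I$. Below, indices on $\psi$ denote derivatives, and repeated indices are summed.

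Take $Y=(Q,V,W)$ as above, with $j\in\{2,3\}$ and $|\gamma|=m-j-1$. Both $\ep\dt Y$ and $\partial_lY$ satisfy \eqref{eq-Y}. We multiply their polarized energy identity by $\psi_l$ and integrate:
\[
\frac d{dt}\int\psi_l\,A_0\ep\dt Y\cdot\partial_lY\,dx=\int\psi_{il}\,(\dt Q\,\partial_lV_i+\dt V_i\,\partial_lQ)\,dx+O(L\mathcal R).
\]
The integral on the right comes from the matrices $\la C_i$, and
\[
\mathcal R(t)=\int\ft\,\ta+\jp X^{-1}(|\ep\dt Y|^2+|\nabla Y|^2)+\jp X^{-3}|Y|^2\,dx .
\]
Integrating by parts in $t$ and in $x_l$, we rewrite that integral as
\[
\frac d{dt}\int\psi_{il}\,Q\,\partial_lV_i\,dx+\int(2\psi_{il}\partial_lQ+Q\,\partial_i\Delta\psi)\,\dt V_i\,dx+O(L\mathcal R).
\]
By \eqref{G} and \eqref{eq-Y}, $|\dt V+\la\nabla Q|\ls(1+\mu_k)|\nabla Y|+|F_Y|$. So the second integral equals
\[
-\la\int\big(2\psi_{il}\partial_iQ\,\partial_lQ-\tfrac12Q^2\Delta^2\psi\big)dx+O(L\mathcal R).
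\]
We integrate in time and sum over $Y$. The terms at $t=0$ and $t=T$ are $\ls L\ep^{3/2}$. The region $|X|>\la^3$ contributes at most $C\la^{-3}T\ep^{3/2}\ls\ep^{5/2}$ to $\|\mathcal Q\|_\star^2$. Therefore
\[
\|\mathcal Q\|_\star^2\ls L\ep^{5/2}+L\ep\int_0^T\mathcal R\,dt .
\]
The first term of $\mathcal R$ is estimated in \eqref{tbounds}. The time integral of the last is $\ls|\omega|_{8/7}|\Gamma_\pm|_8\ls\ep^2$. The weight $\jp X^{-1}$ belongs to the Muckenhoupt class $A_2$, so the operators $R$ are bounded for $\|\cdot\|_\star$, see \cite[Chapter V]{Stein}. By Lemma \ref{lem-E} and \eqref{f2},
\[
\|(\ep\dt Y,\nabla Y)\|_\star\ls\|\nabla^mf\|_\star+\ep\ls\|\mathcal Q\|_\star+\ep .
\]
Since $L\ep$ is small we obtain $\|f_2\|_\star^2\ls\|\mathcal Q\|_\star^2\ls L\ep^{5/2}$, which implies the second assertion.
\end{proof}

We can now improve \eqref{H2}. Lemmas \ref{lem-E} and \ref{lem-strich} give
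\[
\ell\ls\|f_1\|_{W^{k,\infty}}+\|f_0\|_k+E,\qquad\text{hence}\qquad \|\ell\|_{L^2(0,T)}\ls D\ep .
\]
From $[f]_m\ls[f]_0+[\nabla^mf]_0$ we get $\ta\ls\alpha'+\alpha''$, where
\[
\alpha'=[f_1]_0+[f_2]_0,\qquad \|\alpha''\|+|\alpha''|_\infty\ls\|f_0\|+E .
\]
Thus $\|\ta\|\ls D\ep^{3/4}$. The contribution of $\alpha''$ to $\Gamma_\pm$ is $\ls D^2\ep^2$ both in $L^1$ and in $L^\infty$. That of $\alpha'$ is $\ls L\ep^{5/2}$ in $L^\infty$ and $\ls\ep^{-1/2}$ in $L^1$, hence $\ls L\ep^{17/8}$ in $L^8$. So \eqref{H2} holds with $C\delta^{3/4}$ in place of $D'$. By Lemma \ref{lem-slow} and \eqref{rows}, the left sides of \eqref{set} are $\ls\delta$. If $\delta_0$ is small, all our assumptions are therefore recovered with their constants halved.

At $T=0$ they hold with the same margin. Indeed $\sigma(0)\ls\delta\omega$ and $\tilde u(0)=(\Pi^0_++\Pi^0_-)u_0$, while $f(0)=0$ and the formulas for $E_j$ give $\|\ta(0)\|\le C_M\ep$. For fixed $\la$, \eqref{set} bounds $u$ in $W^{1,\infty}$, and hence in $C([0,T];H^{m+1})\cap C^1([0,T];H^m)$. So the solution can be continued beyond $T$ by a step independent of $T$. During a short enough step, the supremum in time of the increment of each amplitude along the lines $y\mp te$ is as small as we wish in $L^2\cap L^\infty$. We add the increment of $\sigma_\pm$ to $g_\pm$, and all the assumptions persist. After finitely many steps we reach $T=\tau_*\la^2$.

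Finally, $u=u^s+\bar u+r$ gives
\begin{equation}\label{final}
\|Z^\pm\|_m\ls\delta,\qquad \|P_Sv\pm h-Z^\pm\|_m+\|(q-\bar q,P_Gv-\bar v)\|_m\ls\ep^{3/4}.
\end{equation}
Together with \eqref{free}, this proves \eqref{uniform}. \qed

\section{Proof of Theorem \ref{th-short}}\label{sec-short}

By Lemma \ref{lem-low} with $l=k$, the right side of \eqref{elsasser} satisfies
\[
\|F^\pm(t)\|\le C_M\big(\ep^2+\jp{\la t}^{-1}+\ell(t)\big).
\]
Let $X^\pm(t,y)=Z^\pm(t,y\mp te)$. From \eqref{H2} and \eqref{product} we obtain, for $0\le t_1\le t_2\le\tau_*\la^2$,
\begin{equation}\label{equi}
\|X^\pm(t_2)-X^\pm(t_1)\|\le C\jp{t_1}^{-2}+C_M\ep\,(L+\sqrt{t_2-t_1}).
\end{equation}

On a fixed interval $[0,t_0]$ we have $F^\pm\to0$ in $L^1L^2$. Also $Z^\pm$ is bounded in $H^m$, and $Z^\pm(0)\to w_0\pm b_0$ in $L^2$. The $L^2$ estimate for the difference of two solutions of \eqref{elsasser} shows that $Z^\pm$ converges in $C([0,t_0];L^2)$. The limit $z^\pm$ is defined for all $t\ge0$, is bounded in $H^m$, and solves \eqref{elsasser} with $F^\pm=0$. This is \eqref{inc} in the variables $z^\pm=w\pm(B-e)$. The same estimate gives uniqueness. Passing to the limit in \eqref{equi}, we see that $z^\pm_\infty$ exists and that
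\begin{equation}\label{scatter}
\|z^\pm(t,\cdot\mp te)-z^\pm_\infty\|\le C\jp t^{-2},\qquad \|z^\pm_\infty\|=\|w_0\pm b_0\| .
\end{equation}
The equality holds because $\|z^\pm(t)\|$ is conserved.

For $t\ge t_0$, \eqref{equi} and \eqref{scatter} give
\begin{equation}\label{compare}
\|Z^\pm(t)-z^\pm(t)\|\le\|Z^\pm(t_0)-z^\pm(t_0)\|+C\jp{t_0}^{-2}+C_M\ep(L+\sqrt t).
\end{equation}
We let first $\la\to\infty$ and then $t_0\to\infty$. By \eqref{final} we get \eqref{conv-short} in $L^2$. Interpolation with the bounds in $H^m$ gives the statements in $H^{m-1}$. \qed

\section{Proof of Theorem \ref{th-long}}\label{sec-long}

The reflection $x_3\mapsto-x_3$, combined with $H\mapsto-H$, exchanges the two families. So we consider only the upper sign, and we write $\Omega=\Omega_+$. Note that $\Omega\ls\jp{y_\perp}^{-2}$ everywhere and $\Omega\ls\jp y^{-2}$ for $y_3<0$. For a field $\cB=e+b$ we again write $n=\frac12(|\cB|^2-1)$.

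Suppose that $(\cB,\eta)$ satisfies the last two equations of \eqref{ck} at a given time, with $\nabla\cdot b=0$, $b\in H^2$, $b\otimes\eta\in H^1$ and $\jp{y_3}^{-1}\nabla\eta\in L^2$. Then
\begin{equation}\label{eta}
\partial_3\eta=-P_S\nabla\cdot(b\otimes\eta)+\tfrac12\partial_3P_G(n\cB).
\end{equation}
Indeed, the difference of the two sides has zero divergence and zero curl. It is therefore a harmonic polynomial, and it vanishes because it lies in $\jp{y_3}L^2$.

\begin{lemma}\label{lem-exist}
Every sequence $\la\to\infty$ has a subsequence along which $X^+(\la^2\tau)\to2b(\tau)$ in $L^2$, locally uniformly for $\tau\in(0,\tau_*]$. Here $e+b$ is the magnetic field of an admissible solution of \eqref{ck} with $b(0)=\frac12z^+_\infty$.
\end{lemma}

\begin{proof}
The profiles $X^+$ are bounded in $H^m$. By Lemmas \ref{lem-cons} and \ref{lem-slow}, $[X^+]_{m-1}\le C\delta\omega$ up to an error which tends to zero in $L^2\cap L^\infty$. So for each $\tau$ the sequence is relatively compact in $L^2$. By \eqref{equi} and the Ascoli--Arzel\`a argument a subsequence converges as stated. The limit is solenoidal and bounded in $H^m$, and $\|b\|_{m-1,y}\ls\delta\omega(y)$. By \eqref{scatter} and \eqref{compare}, $\|2b(\tau)-z^+_\infty\|\le C_M\sqrt\tau$.

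We now use the variables $\tau=\ep^2t$, $y=x+te$ and define
\[
\zeta^\la=\la^2(v-h),\qquad \mathsf n^\la=\la^2(1-\rho).
\]
The velocity in the moving frame is $v+e=H+\ep^2\zeta^\la$. Hence \eqref{mhd} gives exactly
\begin{equation}\label{frame}
\begin{gathered}
\partial_\tau H=\nabla\times(\zeta^\la\times H),\qquad
\partial_\tau\rho+\nabla\cdot(\rho\zeta^\la-\mathsf n^\la H)=0,\\
\partial_\tau\{\rho(H+\ep^2\zeta^\la)\}+\nabla\cdot\big\{\rho(H\otimes\zeta^\la+\zeta^\la\otimes H+\ep^2\zeta^\la\otimes\zeta^\la)-\mathsf n^\la H\otimes H\big\}=-\la^3\nabla q .
\end{gathered}
\end{equation}
On compact subsets of $(0,\tau_*]\times\R^3$ we have $\rho\to1$ and $H\to\cB=e+b$ uniformly.

The field $\zeta^\la$ is the sum of $\la^2Z^-$ and of components of $\la^2(\bar u+f_1)$ and $\la^2(f_0+E_0)$. Note that $\|\la^2F\|_{L^2(d\tau)}=\la\|F\|_{L^2(dt)}$. By \eqref{free} and Lemma \ref{lem-strich}, $\la^2(\bar u+f_1)\to0$ in $L^2_{loc}$. By Lemmas \ref{lem-E} and \ref{lem-strich}, $\la^2(f_0+E_0)$ is bounded in $L^2(0,\tau_*;H^k)$. For $Z^-$ we use \eqref{H1} on the line $y-te$, for $t\ge\tau_0\la^2$ with $\tau_0>0$. The packet is $O(t^{-3})$ there. The wake is estimated by \eqref{wake}. By H\"older's inequality, the $L^2(dt)$ norm of $g_-(y-2te)$ is $\ls T^{3/8}|g_-|_8\ls\ep^{5/4}$. Thus
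\[
\limsup_{\la\to\infty}\int_{\tau_0}^{\tau_*}\|\la^2Z^-\|_{k,y}^2\,d\tau\ls\Omega(y)^2 .
\]
Along a further subsequence $\zeta^\la\rightharpoonup\zeta$ in $L^2_{loc}$, and
\begin{equation}\label{zeta}
\int_0^{\tau_*}\Big(\int\jp{y_3}^{-2}\|\zeta\|_{k,y}^2\,dy+\int_{y_3<0}|\zeta|^2dy\Big)d\tau<\infty .
\end{equation}
In the same way $\la^2q$ is bounded in $L^2_{loc}$. Since $\la^2p=\la q-\frac12(|H|^2-1)$, it follows that $\mathsf n^\la\to n$ in $L^2_{loc}$.

We pass to the limit in \eqref{frame} and set $\eta=\zeta-\frac12n\cB$. The first two equations give $\partial_\tau\cB=\nabla\times(\eta\times\cB)$ and $\nabla\cdot\eta=\frac12\cB\cdot\nabla n$. The third says that
$\partial_\tau\cB+\nabla\cdot(\cB\otimes\eta+\eta\otimes\cB)$
is a gradient. As $\nabla\times(\eta\times\cB)=\nabla\cdot(\cB\otimes\eta-\eta\otimes\cB)$, this field equals $2\cB\cdot\nabla\eta$. We have obtained \eqref{ck}.

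The field $\eta$ also satisfies \eqref{zeta}. So $\|\eta\|_{k,y}\le c(\tau)\jp{y_3}$ for some $c\ge1$ in $L^2(0,\tau_*)$. For almost every $\tau$, \eqref{eta} now gives $[\partial_3\eta]_{k-1}\ls c\jp y^{-2}$. We integrate from $y_3=-\infty$, where $\eta$ vanishes by \eqref{zeta}, and get $\|\eta\|_{k-1,y}\ls c$. A second use of \eqref{eta} gives $[\partial_3\eta]_{k-2}\ls c\,\omega$, hence $\|\eta\|_{k-2,y}\ls c\,\Omega$. So the solution is admissible if $\delta_0$ is small.
\end{proof}

\begin{lemma}\label{lem-unique}
If $\delta_1$ is small, an admissible solution of \eqref{ck} is determined by $b(0)$.
\end{lemma}

\begin{proof}
Let $(\cB,\eta)$ and $(\cB',\eta')$ be two admissible solutions, with the same function $c\ge1$. Put
\[
\dot b=b-b',\qquad \dot\eta=\eta-\eta',\qquad d=\tfrac12P_G(n\cB-n'\cB'),\qquad \theta=\dot\eta-d .
\]
Then $\|d\|\ls\|\dot b\|$ and $\nabla\cdot\theta=0$. Since $d$ is a gradient, $b\cdot\nabla d=\nabla(b\cdot d)-\sum_jd_j\nabla b_j$. So \eqref{eta} gives
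\begin{equation}\label{theta}
\cB\cdot\nabla\theta+\nabla\varpi=\sum_jd_j\nabla b_j-\dot b\cdot\nabla\eta',\qquad
\varpi=b\cdot d+R(b\otimes\dot\eta+\dot b\otimes\eta').
\end{equation}
Let $\Lambda=\|\jp{y_3}^{-1}\theta\|$, which is finite. Then $\|\varpi\|\le C(\delta_1\Lambda+c\|\dot b\|)$, with an absolute constant $C$.

We multiply \eqref{theta} by $\psi\theta$, where $\psi=\operatorname{arccot}y_3\in(0,\pi)$, and integrate by parts. The terms at infinity vanish because $|\theta|\le2c\,\Omega+|d|$ and $d,\varpi\in L^2$. We have $\psi'=-\jp{y_3}^{-2}$, $\cB_3\ge\frac12$ and $\psi\jp{y_3}(\omega+\Omega)\le C$. Hence
\[
\Lambda^2\le C\Lambda(\|\varpi\|+c\|\dot b\|).
\]
For small $\delta_1$ this gives $\|\jp{y_3}^{-1}\dot\eta\|\ls c\|\dot b\|$.

By \eqref{eta}, $\cB\cdot\nabla\eta$ is a gradient in $L^2$. So the first equation of \eqref{ck} can be written
\[
\partial_\tau b=-P_S\big\{\eta\cdot\nabla b+\tfrac12\cB\,\big(\cB\cdot(\cB\cdot\nabla)b\big)\big\}.
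\]
We subtract the two equations and multiply by $\dot b$. Two terms contain derivatives of $\dot b$. One is $\int\dot b\cdot(\eta\cdot\nabla)\dot b=-\frac12\int(\nabla\cdot\eta)|\dot b|^2$. The other is, up to terms of order zero, $\frac12\int(\cB\cdot\dot b)\,\cB\cdot\nabla(\cB\cdot\dot b)=0$. Moreover $\|\dot\eta\cdot\nabla b'\|\ls c\|\dot b\|$. Thus $\frac d{d\tau}\|\dot b\|^2\ls c\|\dot b\|^2$. If $\dot b(0)=0$, then $\dot b=0$ and $\dot\eta=0$.
\end{proof}

By the two lemmas the whole family $X^+(\la^2\tau)$ converges to $2b^+(\tau)$ in $L^2$, uniformly on $[\tau_0,\tau_*]$ for each $\tau_0>0$. For $t_\la\le t\le\tau_0\la^2$, \eqref{scatter} and \eqref{compare} show that both $X^+(t)$ and $2b^+(\ep^2t)$ are within $C_M\sqrt{\tau_0}+o(1)$ of $z^+_\infty$. We let $\tau_0\to0$. Then \eqref{final} and interpolation give \eqref{conv-long}. \qed

\section{Proof of Theorem \ref{th-sharp}}\label{sec-sharp}

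\begin{lemma}\label{lem-steady}
If $\delta_1$ is small and an admissible solution of \eqref{ck} has $b$ constant on a time interval, then $b=0$ on that interval.
\end{lemma}

\begin{proof}
We take the upper sign. Fix a time at which $c(\tau)<\infty$, the last two equations of \eqref{ck} hold, and $\nabla\times(\eta\times\cB)=0$. Then $\eta\times\cB=\nabla\varphi$, and $\varphi$ is constant on the field lines of $\cB$. Since $\cB_3\ge\frac12$ and $|b|\le\delta_1\omega$, every field line comes from $y_3=-\infty$, and any two of them stay at bounded distance. As $|\nabla\varphi|\ls c\,\Omega_+\to0$ for $y_3\to-\infty$, the function $\varphi$ is constant. Thus $\eta=a\cB$ for a scalar function $a$. The last equation of \eqref{ck} becomes $\cB\cdot\nabla(a-\frac12n)=0$. Both $a$ and $n$ vanish at $y_3=-\infty$, so $a=\frac12n$. The second equation of \eqref{ck} now reads
\begin{equation}\label{steady}
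\nabla\cdot(n\cB\otimes\cB)+\nabla\varpi=0
\end{equation}
for some function $\varpi$.

The first two components of $\nabla\varpi$ are $O(\omega^2)$ and the third is $O(\omega)$. So we may normalize $\varpi=O(\jp y^{-5})$. We multiply the first two components of \eqref{steady} by $y_\perp$ and integrate:
\begin{equation}\label{virial}
\int(n|b_\perp|^2+2\varpi)\,dy=0 .
\end{equation}
By the third component of \eqref{steady} and by $\nabla\cdot b=0$, the integrals $\int(n\cB_3^2+\varpi)\,dy_\perp$ and $\int b_3\,dy_\perp$ do not depend on $y_3$. They tend to zero as $|y_3|\to\infty$, so they vanish. Now $n=b_3+\frac12|b|^2$ and $\cB_3^2=1+2n-|b_\perp|^2$. Hence
\[
\int\varpi\,dy_\perp=-\int\big(\tfrac12|b|^2+2n^2-n|b_\perp|^2\big)dy_\perp .
\]
Inserting this in \eqref{virial} we find $\int(|b|^2+4n^2-3n|b_\perp|^2)\,dy=0$. Since $3n<1$, it follows that $b=0$.
\end{proof}

Suppose that the lower limit in Theorem \ref{th-sharp} is zero for some $\tau>0$. By \eqref{conv-long} and \eqref{scatter}, $b^\pm=\pm\frac12z^\pm_\infty$ on $[0,\tau]$ for both signs. Lemma \ref{lem-steady} gives $z^\pm_\infty=0$, and then \eqref{scatter} gives $w_0=b_0=0$. This proves the theorem. \qed

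\appendix
\section{Properties of local norms and of the wave group}

\begin{lemma}\label{A1}
(i) We have $K*K\simeq K$, and $K*\jp\cdot^{-a}\ls\jp\cdot^{-a}$ for $0\le a\le3$. If $F=K*g$ with $g\ge0$, then $F(y)\simeq F(y')$ for $|y-y'|\le10$, and so $|F|_\infty\ls|F|_p\ls|g|_p$.

(ii) We have $\|[f]_l\|\simeq\|f\|_l$, $\|f\|_{l,y}\ls[f]_l(y)$ and $[f]_l\ls[f]_0+[\nabla^lf]_0$. If $l\ge2$, then $[fg]_l\ls K*([f]_l[g]_l)$.

(iii) If $1\le d\le l$ are integers and $f\in H^l$, then $[R_df]_{l-d}\ls[f]_l$.
\end{lemma}

\begin{proof}
Part (i) is elementary. Part (ii) follows from the interpolation and product inequalities on a ball. For (iii), split $f$ by a cut-off equal to one on $\{|x-y|<2\}$. For the inner part use that $R_d$ maps $H^l$ into $H^{l-d}$. For the outer part use that the kernel of $R_d$ and its derivatives are $O(|x|^{-4})$ for $|x|\ge1$.
\end{proof}

Fix $\chi_0\in C_c^\infty(\{|x|<1\})$, equal to one near $0$. Let $b(x,\xi)$ be homogeneous of degree zero and smooth in $\xi\ne0$. We denote by $\Op(b)$ the operator whose kernel is that of $b(x,D)$ multiplied by $\chi_0(x-x')$. Let $\mathsf B=\{|x-y|<3\}$. Let $|b|_{\mathsf B}$ be the supremum, for $x\in\mathsf B$ and $|\xi|=1$, of $b$ and of its $\xi$-derivatives up to a fixed large order.

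\begin{lemma}\label{A2}
(i) We have $\|\Op(b)f\|_{0,y}\ls|b|_{\mathsf B}\|f\|_{L^2(\mathsf B)}$ and $[\partial_j,\Op(b)]=\Op(\partial_jb)$.

(ii) For a Lipschitz function $g(x)$,
\[
\|\Op(b)(g\,\partial_jf)-\Op(bg)\partial_jf\|_{0,y}\ls|b|_{\mathsf B}\|g\|_{W^{1,\infty}(\mathsf B)}\|f\|_{L^2(\mathsf B)} .
\]

(iii) If $\sum_jb_j\xi_j=0$, then $\|\sum_j\Op(b_j)\partial_jf\|_{0,y}\ls\sum_j|b_j|_{\mathsf B}\|f\|_{L^2(\mathsf B)}$.

(iv) If $b=b(\xi)$ and $|\gamma|\ge1$, then $[(b(D)-\Op(b))\dg f]_0\ls|b|_{\mathsf B}[f]_0$.
\end{lemma}

\begin{proof}
An expansion of $b$ in spherical harmonics reduces (i) and (ii) to symbols independent of $x$. For these $\Op(b)$ is a classical pseudodifferential operator of order zero. So (i) is its boundedness on $L^2$, and (ii) is the commutator estimate of Calder\'on \cite{Calderon}; see also \cite{Taylor}. In (iii) the kernel is $\sum_jk_j\partial_j\chi_0$, where $k_j$ is the kernel of $b_j(x,D)$, and this function is bounded. In (iv) the kernel is $O(K)$.
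\end{proof}

Let $\phi$ be as in Lemma \ref{lem-proj}. For small $\ep$ the surface $\{\phi=1\}$ is close to the unit sphere in $C^\infty$. Let $\phi^*(x)=\max_{\phi(\xi)=1}x\cdot\xi$, which is a norm close to $|x|$, and put
\begin{equation}\label{kernel}
\mathcal K(t,x)=\jp{\la|t|+|x|}^{-1}\jp{\la|t|-\phi^*(x)}^{-2}.
\end{equation}

\begin{lemma}\label{A3}
Let $S(t)=\exp(\pm i\la t\phi(D))R$.

(i) The kernel of $S(t)(1-\Delta)^{-2}$ is $\ls\mathcal K$. Consequently
\[
|S(t)g(x)|\ls\mathcal K(t,x)\sum_{|\gamma|\le4}|\jp\cdot^3\dg g|_1 .
\]

(ii) Let $T\le\tau_*\la^2$ and $f(t)=S(t)g+\int_0^tS(t-s)F(s)\,ds$. If $\|F(t)\|_{l+4,y}\le\Phi_1(t,y)+\Phi_2(t,y)$ with $\Phi_1,\Phi_2\ge0$, then
\[
\|f\|_{L^\infty H^l}+(\ep L)^{-1/2}\|f\|_{L^2W^{l,\infty}}\ls\|g\|_{l+2}+\|\Phi_1\|_{L^1L^2}+(\ep L)^{1/2}\|\Phi_2\|_{L^2L^1}.
\]
\end{lemma}

\begin{proof}
We apply stationary phase on $\{\phi=1\}$, see \cite[Chapter VIII]{Stein}, and integrate by parts in the radial variable. This bounds the part of the kernel with $|\xi|\simeq2^j$ by
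\[
C\,2^{3j}\jp{2^j}^{-4}\jp{2^j(\la|t|+|x|)}^{-1}\jp{2^j(\la|t|-\phi^*(x))}^{-3}.
\]
The sum over $j\in\mathbb Z$ is $\ls\mathcal K$. Since $\mathcal K(t,x-x')\ls\jp{x'}^3\mathcal K(t,x)$, we obtain (i).

In particular $S(t)(1-\Delta)^{-2}$ maps $L^1$ into $L^\infty$ with norm $\ls\jp{\la t}^{-1}$, and $\int_{-T}^T\jp{\la t}^{-1}dt\ls\ep L$. By Young's inequality the Duhamel integral maps $L^2W^{4,1}$ into $L^2L^\infty$ with norm $\ls\ep L$. By the $TT^*$ argument $S(t)(1-\Delta)^{-1}$ maps $L^2$ into $L^2L^\infty$ with norm $\ls(\ep L)^{1/2}$. These bounds and the dual of the last one give (ii), once $F$ is split as $F_1+F_2$ with $\|F_1\|_{l+4}\ls\|\Phi_1\|$ and $\|F_2\|_{W^{l+4,1}}\ls|\Phi_2|_1$. For this, take $\vartheta\in C_c^\infty(\{|x|<1\})$ with integral one, and set $F_i=F\cdot\vartheta*\{\Phi_i/(\Phi_1+\Phi_2)\}$.
\end{proof}

\end{document}
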